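# Limit laws for distances in maps with large faces. Applications to the stable carpets and gaskets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Boltzmann planar maps with heavy-tailed face degrees, of index $\alpha\in(1,2)$, and the graph distance between two random vertices.

On the enumerative side, for one weight sequence of each index, we put the distance-dependent generating function in product form. This extends the product form known for embedded trees: the single exponential that occurs there becomes a continuum of exponentials.

On the asymptotic side, we deduce the limit law of the rescaled distance, with its distribution function, its integer moments and its exact tail. This is the law of the distance between two typical points of the $\alpha$-stable carpet or gasket, of which only the second moment seems to have been known.

We then show that the same law governs all weights of index $\alpha$, bipartite or not, and that an exact identity ties it to the hard edge of random matrices.

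## 1. Introduction

The objects of this paper are planar maps with weighted faces. Given non-negative numbers $q=(q_k)_{k\ge1}$, a map $\mathfrak m$ has weight $w(\mathfrak m)=\prod_f q_{\deg f}$. We write $|\mathfrak m|$ for its number of vertices, and call $q$ *bipartite* if $q_k=0$ for all odd $k$.

Let $\mathbb M$ be the measure that gives mass $w(\mathfrak m)/|\mathrm{Aut}\,\mathfrak m|$ to each ordered pair of distinct vertices of each unrooted map $\mathfrak m$. Let $d$ be the graph distance between these two vertices. Fix $\alpha\in(1,2)$. We say that $q$ has *type $\alpha$* if $\mathbb M$ is finite and, for some $c>0$,
$$\mathbb M(|\mathfrak m|\ge n)\sim \frac{c\,n^{-1/\alpha}}{\Gamma(1-1/\alpha)}.\tag{1}$$
Critical weights with bounded support give the exponent $1/2$ instead. The exponents in (1) are produced by faces of macroscopic size.

Draw $\mathfrak m_n$ among the maps with at least $n$ vertices, with probability proportional to $w/|\mathrm{Aut}|$. Let $d_n$ be the distance between two distinct uniform vertices of $\mathfrak m_n$, and set
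$$\Delta_n=d_n/|\mathfrak m_n|^{1/2\alpha}.$$
Here and below, $1/2\alpha$ means $1/(2\alpha)$. We answer three questions.

1. *Can these maps be counted explicitly by size and distance?* For a particular sequence $q^*$ of type $\alpha$, we obtain a product form whose factors are Fredholm determinants with explicit kernels.

2. *What is the limit law of $\Delta_n$?* For $q^*$, we prove that $\Delta_n$ converges in distribution to a variable $\Delta$. We give $\mathbb P(\Delta>x)$ as a contour integral, and derive the moments of $\Delta$ and an asymptotic equivalent of its tail.

3. *Does this law depend on the weights?* Only through a scale factor. This holds for all weights of type $\alpha$, including non-bipartite ones. The proof relates $\Delta$ to the Bessel point process of index $\alpha-1/2$.

### 1.1. Large faces and the stable carpets and gaskets

Weights of type $\alpha$ arise from statistical mechanics on random maps. They describe what remains of a critical $O(n)$ loop model once the outermost loops are emptied [5, 15]. They also describe critical percolation clusters of random triangulations [3], for which $\alpha=7/6$ and the weights are not bipartite.

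In the bipartite case, Le Gall and Miermont [15] showed that distances to a marked vertex grow like $n^{1/2\alpha}$, and described their limit by a continuous label process. Curien, Miermont and Riera [12] proved that the maps converge as measured metric spaces. The limit is the *$\alpha$-stable carpet* if $\alpha\ge3/2$ and the *$\alpha$-stable gasket* otherwise. They also computed the mass that the excursion measure of the label process gives to paths exceeding a given level, which amounts to the second moment of $\Delta$. To our knowledge, the law of $\Delta$ has not been determined for any $\alpha\in(1,2)$, and no limit theorem for distances has appeared for non-bipartite weights of type $\alpha$.

By contrast, the Brownian case $\alpha=2$ is well understood [6, 7, 13]. There the limit is the supremum of the support of the integrated superBrownian excursion (ISE). Our method comes from its treatment by Bousquet-Mélou [6]. She starts from the product form of Bouttier, Di Francesco and Guitter [7] for trees with labels at most $j$, which for increments $0,\pm1$ reads
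$$T_j=T\,\frac{(1-Z^{j+1})(1-Z^{j+4})}{(1-Z^{j+2})(1-Z^{j+3})}.\tag{2}$$
She then lets $j$ grow while $Z$ approaches $1$, and obtains the limit law as a contour integral.

For maps with bounded degrees, the factors in (2) become determinants whose size grows with the maximal degree [7, 9]. The Hankel determinant formula of Bouttier and Guitter [9] holds for arbitrary weights, but they evaluate it only for bounded degrees. We find the analogue of (2) for large faces, and carry out the programme of [6] on it.

### 1.2. Overview of the paper

Section 2 recalls the results of [8, 9] and establishes the product form. Section 3 derives the law of $\Delta$ and transfers it to the stable carpets and gaskets. Section 4 deals with general weights.

We write $\eta(f;E)$ for the integral of $f$ on $E$ against a measure $\eta$. The letter $C$ denotes constants that may change from line to line. We set
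$$B=\int_0^1 s^{\alpha-1}(1-s)^{-1/2}ds=\frac{\sqrt\pi\,\Gamma(\alpha)}{\Gamma(\alpha+1/2)},\qquad \Pi(dv)=\frac{v^{-1-1/\alpha}\,dv}{\alpha\Gamma(1-1/\alpha)}\quad (v>0).$$
Thus $\Pi(1-e^{-\mu v})=\mu^{1/\alpha}$. Karamata's Tauberian theorem and the monotone density theorem are used as in [4, §1.7].

## 2. Enumerative results

### 2.1. Distances and Hankel determinants

Let $q$ have type $\alpha$, and let $0<t\le1$ be a weight per vertex. Let $\mathbb M'$ give mass $w(\mathfrak m)$ to each rooted map with a marked vertex $o$ whose root edge points to a vertex strictly closer to $o$. Under $\mathbb M'$, the letter $d$ denotes the distance from $o$ to the root vertex. Set
$$R_i(t)=t+t\,\mathbb M'(t^{|\mathfrak m|-2};\,d\le i),\qquad R(t)=\lim_{i\to\infty}R_i(t).$$
Let $F_\ell(t)$ count rooted maps with an unweighted root face of degree $\ell$, with $F_0=t$. Set $H_N(t)=\det(F_{i+j}(t))_{0\le i,j<N}$ and $H_0=1$.

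**Proposition 1 (Mobiles and continued fractions [8, 9]).** *We have*
$$\log(R_i(t)/t)=\mathbb M(t^{|\mathfrak m|-2};\,d\le i),\tag{3}$$
$$H_N=t^N\prod_{i=1}^{N-1}R_i^{N-i},\qquad\text{so that}\qquad R_N=\frac{H_{N+1}H_{N-1}}{H_N^2}.\tag{4}$$
*There is a power series $S(t)$ with non-negative coefficients, zero if $q$ is bipartite, such that, with $P=z+S+R/z$,*
$$S=\sum_k q_k[z^0]P^{k-1},\qquad R=t+\sum_kq_k[z^{-1}]P^{k-1},\qquad \frac{dF_\ell}{dt}=[z^0]P^\ell.\tag{5}$$

These identities are often stated for $t=1$, and Euler's relation restores $t$. For the last one, see also [10]. To obtain (3), recall that $R_i$ counts mobiles with positive labels, rooted at a corner of a vertex labelled $i$. The subtrees around this vertex form a sequence. Forgetting the corner turns the sequence into a cycle, whence the logarithm.

By (3) and Karamata's theorem, condition (1) is equivalent to
$$\log\big(R(1)/R(t)\big)\sim c\,(1-t)^{1/\alpha}\qquad(t\to1).\tag{6}$$
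It forces $q_k>0$ for some $k\ge3$, so that $S(1)<\infty$ by (5).

Let $\omega_t$ be the arcsine law on $[a(t),b(t)]$, where $a=S-2\sqrt R$ and $b=S+2\sqrt R$. Its moments are the numbers $[z^0]P^\ell$. Hence $F_\ell(t)$ is the $\ell$th moment of
$$\nu_t=\int_0^t\omega_s\,ds,\tag{7}$$
and $H_N(t)$ is a Gram determinant for $\nu_t$.

### 2.2. A product form

We now take the bipartite weights $q^*$ whose non-zero terms are
$$q^*_{2k}=(-1)^k\binom{\alpha}{k}\alpha^{-k}\Big/\binom{2k-1}{k}>0,\qquad k\ge2.$$
They appear in [1, 11]. Equation (5) becomes $(1-R/\alpha)^\alpha=1-t$, so that
$$R=\alpha(1-\delta),\qquad \delta=(1-t)^{1/\alpha}.$$
Thus $q^*$ has type $\alpha$, with $c=1$. We set $\beta=\sqrt{\delta/(1-\delta)}$.

Our formulas involve the hypergeometric function
$$\Psi(y)=\int_0^1(1+sy)^{\alpha-1}(1-s)^{-1/2}\,ds .$$

**Lemma 2 (Properties of $\Psi$).** *The function $\Psi$ is analytic outside $(-\infty,-1]$ and extends continuously to each side of this cut. It increases on $[-1,\infty)$, with $\Psi(-1)=1/(\alpha-1/2)$. The ratio $|\Psi(y)|/(1+|y|)^{\alpha-1}$ is bounded above and below by positive constants. For $\kappa>1$,*
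$$\operatorname{Im}\Psi(-\kappa^2+i0)=B\sin(\pi(\alpha-1))\,(\kappa^2-1)^{\alpha-1/2}/\kappa.\tag{8}$$

**Proof.** The first two statements are read off the integral. Only the range $s>\kappa^{-2}$ contributes to the imaginary part in (8), and the substitution $s=\kappa^{-2}+(1-\kappa^{-2})s'$ evaluates it.

If $\operatorname{Im}y>0$, the integrand has its argument in $(0,(\alpha-1)\pi)$, so that $\operatorname{Im}\Psi(y)>0$. Hence $\Psi$ does not vanish on the closed upper half-plane, where $\Psi(y)/y^{\alpha-1}\to B$ as $|y|\to\infty$. Complex conjugation handles the lower half-plane. ∎

For $\kappa\ge1$ and $\beta\ge0$, define
$$\Lambda_\beta(\kappa)=\exp\left(\frac2\pi\int_0^\infty\log\Psi\Big(\frac{\kappa^2p^2}{1+\beta^2\kappa^2(1+p^2)}\Big)\frac{dp}{1+p^2}\right),$$
$$g_\beta(\kappa)=\frac{B\sin(\pi(\alpha-1))}{\pi}\;\frac{(\kappa^2-1)^{\alpha-1/2}\,\Lambda_\beta(\kappa)}{\kappa\,|\Psi(-\kappa^2+i0)|^2}.\tag{9}$$
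We write $\Lambda=\Lambda_0$ and $g=g_0$. By Lemma 2, $g_\beta$ increases to $g$ as $\beta\downarrow0$. Moreover $\Lambda(\kappa)\le C\kappa^{2\alpha-2}$, so that $g$ is bounded.

**Proposition 3 (Maps with two vertices at bounded distance).** *Let $q=q^*$ and $N\ge1$. At $t=1$,*
$$R_N(1)=\alpha\left(1-\frac{\alpha(\alpha-1)}{(N+\alpha)(N+\alpha-1)}\right).\tag{10}$$
*For $0<t<1$,*
$$R_N=R\,\frac{u_{N+1}u_{N-1}}{u_N^2},\qquad u_N=\det(I-\mathsf H_N),\qquad \mathsf H_N=(\varphi_{j+k})_{j,k>N},\tag{11}$$
*where*
$$\varphi_j=\big(1+(-1)^j\big)\int_{\sinh\xi>\beta}e^{-j\xi}\,g_\beta\Big(\frac{\sinh\xi}\beta\Big)\,d\xi.\tag{12}$$
*Consequently,*
$$\log\frac R{R_N}=\sum_{k\ge1}\frac4k\int e^{-2(N+1)|\xi|}\,(1+e^{-2|\xi|})\sinh^2|\xi|\;\prod_{i=1}^k\frac{2g_\beta(\kappa_i)\,d\xi_i}{1-e^{-2(\xi_i+\xi_{i+1})}}.\tag{13}$$
*Here $|\xi|=\xi_1+\dots+\xi_k$, $\xi_{k+1}=\xi_1$ and $\kappa_i=\beta^{-1}\sinh\xi_i$. The integral is over the region where all $\kappa_i>1$.*

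**Proof.** We first compute $\nu_t$ at the point $x=2\sqrt R\cos\theta$, with $0<\theta<\pi$. In (7), take $R(s)$ as integration variable, so that $ds=(1-R(s)/\alpha)^{\alpha-1}dR(s)$. Then put $R(s)=R\,(1-s'\sin^2\theta)$ with $s'\in(0,1)$. This gives
$$\frac{d\nu_t}{d\omega_t}=R\,\delta^{\alpha-1}\sin^2\theta\;\Psi\Big(\frac{\sin^2\theta}{\beta^2}\Big)\quad(t<1),\qquad \frac{d\nu_1}{d\omega_1}=\alpha B\sin^{2\alpha}\theta.\tag{14}$$
Thus $\nu_1$ has density proportional to $(4\alpha-x^2)^{\alpha-1/2}$. By (4), the numbers $R_N(1)$ are the recurrence coefficients of the monic ultraspherical polynomials for this weight. Their classical values [19, §4.7] give (10).

*The determinant.* Let $t<1$ and $\psi(z)=\Psi\big(-(z-1/z)^2/4\beta^2\big)$. This function is positive and analytic on the unit circle, and invariant under $z\mapsto1/z$ and $z\mapsto-z$.

For a function $f$ on the circle, invariant under $z\mapsto1/z$, with Fourier coefficients $f_j$, set $\mathsf M(f)=(f_{j-k}-f_{j+k})_{j,k\ge1}$. This is the matrix of multiplication by $f$ in the basis $(\sin j\theta)_{j\ge1}$ of $L^2(0,\pi)$. Hence $\mathsf M(\psi)$ is positive definite, with inverse $\mathsf M(1/\psi)$.

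Compute $H_N$ in the basis of monic polynomials $R^{(j-1)/2}\sin j\theta/\sin\theta$. By (14),
$$H_N=R^{N(N-1)/2}\,(R\delta^{\alpha-1}/2)^N\det\big(\mathsf M(\psi)_{jk}\big)_{j,k\le N}.\tag{15}$$

Factor $\psi(z)=\psi_+(z)\psi_+(1/z)$, where $\psi_+(z)=\sum_{j\ge0}c_jz^j$ is analytic and zero-free on the closed unit disc, with $c_0>0$. Let $\mathsf L=(c_{j-k})_{j,k\ge1}$, which is lower triangular and invertible. Let $\varphi_j$ be the Fourier coefficients of
$$\varphi(z)=\psi_+(1/z)^2/\psi(z).$$
The entry $(j,k)$ of $\mathsf L^{T}\mathsf M(1/\psi)\mathsf L$ is
$$\sum_{i,i'\ge0}c_ic_{i'}\big((1/\psi)_{j-k+i-i'}-(1/\psi)_{j+k+i+i'}\big)=\mathbf 1_{j=k}-\varphi_{j+k}.$$
Therefore $I-\mathsf H_0$ is positive definite, and $\mathsf M(\psi)=\mathsf L(I-\mathsf H_0)^{-1}\mathsf L^T$. The operator $\mathsf H_0$ is of trace class, because $\varphi_j$ decays exponentially.

As $\mathsf L$ is triangular, the determinant in (15) is $c_0^{2N}$ times the $N$th leading minor of $(I-\mathsf H_0)^{-1}$. By Jacobi's identity for complementary minors, this minor equals $u_N/u_0$. Now (4) gives (11).

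*The coefficients.* By Lemma 2, $\varphi$ is analytic and bounded in $|z|\ge1$, outside the two real half-lines where $|z-1/z|\ge2\beta$. For $j\ge1$, push the contour in Cauchy's formula for $\varphi_j$ onto these cuts.

The positive cut contributes $\pi^{-1}\int\operatorname{Im}\varphi(e^\xi+i0)\,e^{-j\xi}d\xi$. Since $\varphi$ is even, the negative cut contributes $(-1)^j$ times as much. With $\sinh\xi=\beta\kappa$, we have $\psi(e^\xi+i0)=\Psi(-\kappa^2-i0)$. Moreover, Poisson's formula and the symmetries of $\psi$ give
$$\log\psi_+(e^{-\xi})^2=\frac2\pi\int_0^{\pi/2}\frac{\sinh\xi\cosh\xi}{\sinh^2\xi+\sin^2\theta}\,\log\Psi\Big(\frac{\sin^2\theta}{\beta^2}\Big)d\theta .$$
The substitution $\tan\theta=p\tanh\xi$ identifies this with $\log\Lambda_\beta(\kappa)$. Together with (8), this proves (12).

*The expansion.* By (12), $\mathsf H_N$ is positive semi-definite. As $I-\mathsf H_N$ is a compression of $I-\mathsf H_0$, the eigenvalues of $\mathsf H_N$ lie in $[0,1)$. Hence $-\log u_N=\sum_{k\ge1}\operatorname{Tr}(\mathsf H_N^k)/k$.

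In each trace, all indices have the same parity. Summing the geometric series that start at $N+1$ and at $N+2$, we find
$$\operatorname{Tr}(\mathsf H_N^k)=\int e^{-2(N+1)|\xi|}(1+e^{-2|\xi|})\prod_{i=1}^k\frac{2g_\beta(\kappa_i)\,d\xi_i}{1-e^{-2(\xi_i+\xi_{i+1})}}.$$
Taking the second difference in $N$ gives (13). ∎

**Remarks.**

**1.** At $\alpha=2$, the weights $q^*$ count quadrangulations and $\Psi(y)=2+4y/3$. The cut is replaced by a pole of $1/\Psi$, and $\varphi_{2j}=(1-Z^2)Z^j$ for some $Z<1$. Then $u_N=(1-Z^{N+1})(1-Z^{N+2})$, and (11) is the product form (2) with $N=j+1$.

**2.** The passage from (15) to a Fredholm determinant is an instance of the Borodin–Okounkov type identities of Basor and Ehrhardt [2]. Wiener–Hopf factors like $\Lambda$ play a similar role in Kwaśnicki's spectral theory on the half-line [14].

## 3. The limit law, and distances in the stable carpets and gaskets

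In this section $q=q^*$. Let $\Theta$ be the positive measure on $[1,\infty)$ defined by
$$\int f\,d\Theta=\sum_{k\ge1}\frac8k\int_{(1,\infty)^k}f(|\kappa|)\,|\kappa|^2\prod_{i=1}^k\frac{g(\kappa_i)\,d\kappa_i}{\kappa_i+\kappa_{i+1}},$$
where $|\kappa|=\kappa_1+\dots+\kappa_k$ and $\kappa_{k+1}=\kappa_1$. Set
$$G(z)=\int e^{-2z\kappa}\,\Theta(d\kappa),\qquad \zeta_\alpha(s)=\int\kappa^{-s}\,\Theta(d\kappa).$$
We shall see that these integrals converge for $\operatorname{Re}z>0$ and for $s>2$, respectively.

**Theorem 4.** *The variable $\Delta_n$ converges in distribution to a finite variable $\Delta$. For $x>0$,*
$$\mathbb P(\Delta>x)=\frac{\alpha\Gamma(1-1/\alpha)}{2i\pi}\int_{1-i\infty}^{1+i\infty}e^{\mu}\,\mu^{1/\alpha}\,G\big(x\mu^{1/2\alpha}\big)\,d\mu.\tag{16}$$
*The first two moments are*
$$\mathbb E(\Delta)=\frac{\Gamma(1-1/\alpha)}{\pi\,\Gamma(1-1/2\alpha)}\int_0^\infty\log\frac{\Psi(p^2)}{Bp^{2\alpha-2}}\,dp,\qquad \mathbb E(\Delta^2)=\alpha(\alpha-1)\Gamma(1-1/\alpha).$$
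*For real $s>2$,*
$$\mathbb E(\Delta^s)=\frac{\alpha\,\Gamma(1-1/\alpha)\,\Gamma(s+1)\,\zeta_\alpha(s)}{2^s\,\Gamma\big((s-2)/2\alpha\big)}.$$
*As $x\to\infty$, with $\mu_0=(x/\alpha)^{2\alpha/(2\alpha-1)}$,*
$$\mathbb P(\Delta>x)\sim\frac{\alpha^{1-\alpha}(2\alpha-1)^{3/2}\,\Gamma(\alpha)\Gamma(1-1/\alpha)\sin(\pi(\alpha-1))\,\Lambda(1)}{2\pi}\;\mu_0^{1/\alpha-\alpha}\,e^{-(2\alpha-1)\mu_0}.\tag{17}$$

The proof occupies Sections 3.1 to 3.4. The next statement, proved in Section 3.5, gives the geometric meaning of the theorem.

**Proposition 5 (The two-point law of the stable carpets and gaskets).** *Up to a constant factor, $\Delta$ has the law of the distance between two independent points sampled from the volume measure of the $\alpha$-stable carpet or gasket of unit mass.*

**Remark.** Two limiting cases provide checks, which are not used in the proofs.

- At $\alpha=2$, the measure $g(\kappa)d\kappa$ is replaced by an atom of mass $2\kappa_0$ at $\kappa_0=\sqrt{3/2}$. Then $G(z)=3/\sinh^2(\kappa_0z)$ and $\zeta_2(s)=12\kappa_0^{-s}\zeta(s-1)$. Formula (16) and the moments become those of the variable $N$ of [6], with $N=\kappa_0\Delta$.
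- As $\alpha\to1$, the first two moments tend to $\sqrt\pi/2$ and $1$, and the right-hand side of (17) tends to $e^{-x^2}$. These are the values for the Rayleigh law, as expected of a map with one giant face.

### 3.1. Convergence of the generating function

**Lemma 6.** *The function $G$ is finite on $(0,\infty)$. If $t\to1$ and $\beta N\to x>0$, then*
$$\beta^{-2}\log\big(R(t)/R_N(t)\big)\to G(x).$$

**Proof.** By (13), the left-hand side equals $\int e^{-2\beta(N+1)\kappa}\,\Theta_\beta(d\kappa)$. Here $\Theta_\beta$ is the positive measure, independent of $N$, obtained by taking $|\xi|/\beta$ as variable.

We claim that $\Theta_\beta\to\Theta$ vaguely. For small $\beta$, we have $\xi_i\ge\beta/2$. So a bounded range of $|\xi|/\beta$ involves boundedly many values of $k$, and bounded $\kappa_i$. On such a range, $g_\beta\to g$ boundedly, and uniformly
$$\frac{|\xi|}\beta\to|\kappa|,\qquad \frac{4(1+e^{-2|\xi|})\sinh^2|\xi|}{\beta^2}\to8|\kappa|^2,\qquad \frac{2\,d\xi_i/d\kappa_i}{1-e^{-2(\xi_i+\xi_{i+1})}}\to\frac1{\kappa_i+\kappa_{i+1}}.$$
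This proves the claim.

Next, (3) and (10) give
$$\log\frac{R(t)}{R_N(t)}=\mathbb M(t^{|\mathfrak m|-2};\,d>N)\le\mathbb M(d>N)\le\frac C{N^2}.\tag{18}$$
Hence $\int e^{-2x\kappa}\Theta_\beta(d\kappa)$ stays bounded as $\beta\to0$, for every $x>0$. The bound at $x/2$ controls the tails of the integral at $x$, and the lemma follows from the vague convergence. ∎

Since $\Theta$ is carried by $[1,\infty)$, the function $G$ is analytic for $\operatorname{Re}z>0$ and decays exponentially as $\operatorname{Re}z\to\infty$.

### 3.2. The limit law and its distribution function

We introduce the scaling for any $q$ of type $\alpha$, as it will serve again in Section 4. Let $\epsilon=2$ if $q$ is bipartite, and $\epsilon=1$ otherwise. Set
$$L_n=(\epsilon/2c)^{1/2}\,n^{1/2\alpha}.$$
Let $\eta_n$ be $n^{1/\alpha}/c$ times the image of $\mathbb M$ under
$$(v,y)=\big((|\mathfrak m|-2)/n,\;d/L_n\big).$$

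By (3) and (6), $\eta_n(1-e^{-\mu v})\to\mu^{1/\alpha}$ for all $\mu>0$. Subtracting the values at $\mu+1$ and at $\mu$, we see that the $v$-marginal of $(1-e^{-v})\eta_n$ converges weakly to $(1-e^{-v})\Pi$. The finite measures $(1-e^{-v})\eta_n$ are therefore tight on $(0,\infty)\times[0,\infty]$. Each limit point has the form $(1-e^{-v})\eta$, where $\eta$ has first marginal $\Pi$.

Return to $q^*$, for which $L_n=n^{1/2\alpha}$. If $t=e^{-\mu/n}$, then $\beta L_n\to\mu^{1/2\alpha}$. So (10) and Lemma 6 give, for $r>0$,
$$\eta_n(y>r)\to\frac{\alpha(\alpha-1)}{r^2},\qquad \eta_n(e^{-\mu v};\,y>r)\to\mu^{1/\alpha}G(r\mu^{1/2\alpha}).$$
Every limit point thus satisfies
$$\eta(1-e^{-\mu v};\,y>r)=\alpha(\alpha-1)r^{-2}-\mu^{1/\alpha}G(r\mu^{1/2\alpha}).$$
This holds first outside a countable set of values of $r$, and then for all $r>0$ by right-continuity. Letting $\mu\to\infty$, we obtain
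$$\eta(y>r)=\frac{\alpha(\alpha-1)}{r^2},\qquad \eta(e^{-\mu v};\,y>r)=\mu^{1/\alpha}G(r\mu^{1/2\alpha}).\tag{19}$$

Together with the first marginal, (19) determines $\eta$. Hence the whole sequence converges. Also, $\eta(y=\infty)=0$.

By the same uniqueness, the image of $\eta$ under $(v,y)\mapsto(\lambda v,\lambda^{1/2\alpha}y)$ is $\lambda^{1/\alpha}\eta$, for every $\lambda>0$. In the coordinates $(v,\,yv^{-1/2\alpha})$, the measure $\eta$ is therefore the product of $\Pi$ and of a probability measure on $[0,\infty)$. We define $\Delta$ to have this law.

The law of $(v,y)$ for $\mathfrak m_n$ is obtained by restricting $\eta_n$ to $|\mathfrak m|\ge n$, weighting it by $1/(|\mathfrak m|(|\mathfrak m|-1))$, and normalizing. It converges to the normalized version of $v^{-2}\mathbf 1_{v\ge1}\,\eta$, under which $yv^{-1/2\alpha}$ is still distributed as $\Delta$. This proves that $\Delta_n\to\Delta$ in distribution.

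The second identity in (19) now reads
$$\int_0^\infty e^{-\mu v}\,\mathbb P(\Delta>xv^{-1/2\alpha})\,\Pi(dv)=\mu^{1/\alpha}G(x\mu^{1/2\alpha}).$$
It extends analytically to $\operatorname{Re}\mu>0$. There $|\arg\mu^{1/2\alpha}|<\pi/4$, so the right-hand side is integrable on every vertical line. The inverse Laplace transform is thus continuous in $v$. Since $\mathbb P(\Delta>\cdot)$ is monotone, the inversion formula holds at every $v$. At $v=1$ it gives (16), on any line $\operatorname{Re}\mu=\text{const}>0$.

### 3.3. The moments

**The case $s>2$.** By (19), $G(x)=\eta(e^{-v};\,y>x)\le\alpha(\alpha-1)/x^2$. So $\int_0^\infty sx^{s-1}G(x)\,dx$ is finite. By the definition of $G$, it equals $2^{-s}\Gamma(s+1)\zeta_\alpha(s)$. It also equals
$$\eta(e^{-v}y^s)=\mathbb E(\Delta^s)\,\frac{\Gamma((s-2)/2\alpha)}{\alpha\Gamma(1-1/\alpha)}.$$
Comparing the two values gives the announced formula.

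**The case $s=2$.** We have $\eta(y>1)=\mathbb E\,\Pi(v>\Delta^{-2\alpha})=\mathbb E(\Delta^2)/\Gamma(1-1/\alpha)$. It remains to use (19).

**The case $s=1$.** The monic orthogonal polynomial of degree $N$ for $\nu_t$ has squared norm $H_{N+1}/H_N=tR_1\cdots R_N$. Szegő's theorem [19, §12.7] therefore states that
$$t\prod_{i\ge1}\frac{R_i(t)}{R(t)}=2\exp\int\log\frac{d\nu_t}{d\omega_t}\,d\omega_t .$$
It applies for all $t\le1$, because the logarithms of the densities (14) are integrable in $\theta$. Take logarithms and compare $t$ with $1$. By (3) and (14),
$$\mathbb M\big((1-t^{|\mathfrak m|-2})(d-1)\big)=\alpha\log(1-\delta)-\log t+\frac2\pi\int_0^{\pi/2}h\Big(\frac{\sin\theta}\beta\Big)d\theta,\tag{20}$$
where
$$h(p)=\log\frac{\Psi(p^2)}{Bp^{2\alpha-2}}=\log\mathbb E\Big[\big(1+1/(Xp^2)\big)^{\alpha-1}\Big]$$
and $X$ has the law $\mathrm{Beta}(\alpha,1/2)$.

The function $h$ is positive and decreasing. It has a logarithmic singularity at $0$, and is $O(p^{-2})$ at infinity since $\mathbb E(1/X)<\infty$. By dominated convergence, the right-hand side of (20) is equivalent to $(2\beta/\pi)\int_0^\infty h(p)\,dp$ as $t\to1$.

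Take $t=e^{-1/n}$. The left-hand side of (20) is $L_n^{-1}\eta_n((1-e^{-v})y)+O(L_n^{-2})$. By (18), $\eta_n(1-e^{-v};\,y>r)\le C\min(1,r^{-2})$. Integrating in $r$ gives
$$\eta_n\big((1-e^{-v})y\big)\to\eta\big((1-e^{-v})y\big)=\mathbb E(\Delta)\,\frac{2\Gamma(1-1/2\alpha)}{\Gamma(1-1/\alpha)}.$$
As $\beta L_n\to1$, the value of $\mathbb E(\Delta)$ follows.

### 3.4. The tail

On $[1,2)$, only the term $k=1$ contributes to $\Theta$, and it has density $4\kappa g(\kappa)$. By (9), as $\kappa\to1$,
$$g(\kappa)\sim\frac{B\sin(\pi(\alpha-1))}\pi\,(\alpha-1/2)^2\,\Lambda(1)\,\big(2(\kappa-1)\big)^{\alpha-1/2}.$$
The rest of $\Theta$ contributes $O(e^{-4\operatorname{Re}z})$ to $G(z)$. Watson's lemma gives, uniformly as $z\to\infty$ with $|\arg z|\le\pi/4$,
$$G(z)\sim C_1z^{-\alpha-1/2}e^{-2z},\qquad C_1=\frac{(2\alpha-1)^2\,\Gamma(\alpha)\sin(\pi(\alpha-1))\,\Lambda(1)}{2\sqrt\pi}.$$

In (16), integrate along $\mu=\mu_0(1+is)$, $s\in\mathbb R$. Then $x\mu^{1/2\alpha}=\alpha\mu_0(1+is)^{1/2\alpha}$, and the exponential factor is $e^{\mu_0f(s)}$, with
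$$f(s)=1+is-2\alpha(1+is)^{1/2\alpha}=1-2\alpha-\frac{2\alpha-1}{4\alpha}s^2+O(s^3).$$
Moreover, $f(0)-\operatorname{Re}f(s)$ is at least a positive constant times $\min(s^2,|s|^{1/2\alpha})$. The saddle point method thus applies, and yields
$$\mathbb P(\Delta>x)\sim\frac{\alpha\Gamma(1-1/\alpha)}{2\pi}\,C_1\,\mu_0^{1+1/\alpha}(\alpha\mu_0)^{-\alpha-1/2}\sqrt{\frac{4\pi\alpha}{(2\alpha-1)\mu_0}}\;e^{-(2\alpha-1)\mu_0}.$$
This is (17), and the proof of Theorem 4 is complete. ∎

### 3.5. The stable carpets and gaskets

We now prove Proposition 5. By (3) and the definition of $R_N$,
$$\mathbb M'(1-t^{|\mathfrak m|-2};\,d\le N)=R_N(1)\Big(1-\exp\big(-\mathbb M(1-t^{|\mathfrak m|-2};\,d\le N)\big)\Big),$$
also for $N=\infty$. As $t\to1$ and $N\to\infty$, the right-hand side is equivalent to $R(1)\,\mathbb M(1-t^{|\mathfrak m|-2};\,d\le N)$. So the argument of Section 3.2 applies to $\mathbb M'/R(1)$, with the same limit $\eta$. Under $\mathbb M'$ conditioned on $|\mathfrak m|\ge n$, the ratio $d/|\mathfrak m|^{1/2\alpha}$ converges in law to $\Delta$.

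The weights $q^*$ are critical, and $q^*_{2k}\sim C(4\alpha)^{-k}k^{-\alpha-1/2}$. They belong to the class studied in [12, 15]. Since they are bipartite, $\mathbb M'$ is the Boltzmann measure on rooted pointed maps, up to the orientation of the root edge. For this measure conditioned on $|\mathfrak m|=n$, we use two results.

- By [15], the labels of the associated mobile, listed either vertex by vertex or corner by corner, converge to the same continuous process after division by $n^{1/2\alpha}$. Hence the rescaled distances from the marked vertex to a uniform edge, such as the root, and to a second uniform vertex have the same limit law.
- By [12], the rescaled map with its uniform measure on vertices converges in the Gromov–Hausdorff–Prokhorov sense to the stable carpet or gasket, up to a scale factor.

So $d/n^{1/2\alpha}$ converges to a multiple of the distance between two independent points of the limit space. Averaging over all sizes at least $n$ does not change this limit, which must therefore have the law of $\Delta$. ∎

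## 4. Other weights and universality

Let $(\lambda_i)$ be the Bessel point process of index $\alpha-1/2$, which describes the hard edge of the Laguerre and Jacobi unitary ensembles. It is the determinantal process on $(0,\infty)$ with kernel
$$\mathbb J(\lambda,\lambda')=\frac14\int_0^1J_{\alpha-1/2}(\sqrt{s\lambda})\,J_{\alpha-1/2}(\sqrt{s\lambda'})\,ds .$$
Let $X,X_1,X_2,\dots$ be independent $\mathrm{Beta}(\alpha,1/2)$ variables, independent of $(\lambda_i)$. Set
$$\tau(r)=\mathbb P\big(X_i\lambda_i>r^2\text{ for all }i\big).$$

**Theorem 7 (Universality).** *Let $q$ be any weight sequence of type $\alpha$, with constant $c$ in (1). Let $\epsilon=2$ if $q$ is bipartite, and $\epsilon=1$ otherwise. Then $\Delta_n$ converges in distribution to $(\epsilon/2c)^{1/2}\Delta$.*

*Moreover, $\Delta>0$ almost surely. If $V$ is independent of $\Delta$, with law $(1-e^{-v})\Pi(dv)$, then for all $r>0$,*
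$$\tau(r)=\exp\Big(-\frac14\,\mathbb E\big[(r-V^{1/2\alpha}\Delta)_+^2\big]\Big).\tag{21}$$

**Comments.**

**1.** The theorem concerns maps with at least $n$ vertices. For non-bipartite weights, we claim neither a limit theorem at size exactly $n$ nor the convergence of the metric spaces.

**2.** The function $\tau$ is a multiplicative statistic of the Bessel process. Such statistics are linked to integrable equations by Ruzza [18].

From now on, $a$, $b$ and $\gamma$ stand for $a(1)$, $b(1)$ and $\sqrt{R(1)}$. Thus $b-a=4\gamma$.

### 4.1. The measures $\nu_t$

**Lemma 8.** *The intervals $[a(t),b(t)]$ increase with $t$, and*
$$b-b(t)\sim(2c\gamma/\epsilon)(1-t)^{1/\alpha}\qquad(t\to1).\tag{22}$$
*The density $\rho$ of $\nu_1$ and the function $\sigma_t=1-d\nu_t/d\nu_1$ satisfy, as $y\downarrow0$ and uniformly in $t$,*
$$\rho(b-y)\sim Cy^{\alpha-1/2},\qquad \sigma_t(b-y)\sim\mathbb P\big(Xy\le b-b(t)\big).\tag{23}$$
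*On $(a,b)$, the density $\rho(x)$ is at least a positive constant times $(b-x)^{\alpha-1/2}(x-a)^{e}$, where $e=\alpha-1/2$ if $q$ is bipartite and $e=1/2$ otherwise.*

**Proof.** The function $b(t)$ is strictly increasing. In the bipartite case, $a(t)=-b(t)$.

In the other case, $S(t)>0$. By (5) at $t=1$, the series $Q(x)=\sum_kq_kx^{k-1}$ converges for $|x|<b$. Let $t<1$, put $x=S+2\sqrt R\cos\theta$, and let $\langle\cdot\rangle$ denote the average over $\theta\in(0,\pi)$. Then (5) reads
$$S=\langle Q(x)\rangle,\qquad R=t+\sqrt R\,\langle Q(x)\cos\theta\rangle.$$
Set $A_0=\langle Q'(x)\rangle$ and $A_1=\langle Q'(x)\cos\theta\rangle$. Both are series in $S$ and $\sqrt R$ with non-negative coefficients. So they are non-negative and non-decreasing in $t$, and $A_1>0$.

Differentiate the two equations in $t$, using $\langle Q(x)\cos\theta\rangle=2\sqrt R\,\langle Q'(x)\sin^2\theta\rangle$. Their sum and difference give
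$$(1-A_0-A_1)\,b'(t)=R^{-1/2},\qquad -(1-A_0+A_1)\,a'(t)=R^{-1/2}.$$
The first identity forces $A_0+A_1<1$, whence $2A_1<1-A_0+A_1<2$. Thus $a(t)$ decreases, and $-a'(t)$ lies between two positive constants for $t\in[1/2,1)$.

Since $R(t)$ is convex, (6) may be differentiated. Using $b(t)-a(t)=4\sqrt{R(t)}$, we obtain in both cases
$$b'(t)\sim\frac{2c\gamma}{\epsilon\alpha}(1-t)^{1/\alpha-1}.$$
This implies (22).

By (7), the measure $\nu_1-\nu_t$ has density
$$\int_t^1\frac{\mathbf 1_{a(s)<x<b(s)}\,ds}{\pi\sqrt{(b(s)-x)(x-a(s))}}.$$
Let $x=b-y$ with $y\downarrow0$, and take $u=b-b(s)$ as variable. Then $|ds|\sim Cu^{\alpha-1}du$ and $x-a(s)\to4\gamma$, uniformly for $u<y$. The density is thus equivalent to a constant times
$$\int_0^{\min(y,\,b-b(t))}u^{\alpha-1}(y-u)^{-1/2}du,$$
uniformly in $t$. The case $t=0$ gives $\rho$, and (23) follows.

At the left end, we use symmetry in the bipartite case. Otherwise, the bounds on $a'(t)$ show that $\rho(a+y)$ is of order $y^{1/2}$. Finally, $\rho\ge(1-s)/(2\pi\gamma)$ on $(a(s),b(s))$, because the intervals are nested. This proves the lower bound. ∎

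### 4.2. Convergence of the Hankel determinants

Let $p_j$ be the orthonormal polynomials of $\nu_1$, and let $K_N(x,x')=\sum_{j<N}p_j(x)p_j(x')$. We need two results on orthogonal polynomials.

The first is Lubinsky's theorem [16]. Suppose that a measure on $[-1,1]$ has an almost everywhere positive density $\rho$, with $\rho(1-y)\sim Cy^{\alpha-1/2}$. Then its kernel, multiplied by $\sqrt{\rho(x)\rho(x')}/2N^2$ and evaluated at $x=1-\lambda/2N^2$ and $x'=1-\lambda'/2N^2$, converges to $\mathbb J(\lambda,\lambda')$, locally uniformly on $(0,\infty)^2$.

By Lemma 8, this applies to $\nu_1$ after an affine change of variable. With $x=b-\gamma\lambda/N^2$ and $x'=b-\gamma\lambda'/N^2$,
$$\gamma N^{-2}\sqrt{\rho(x)\rho(x')}\,K_N(x,x')\to\mathbb J(\lambda,\lambda').\tag{24}$$

The second is the classical bound on the Christoffel functions of Jacobi weights [17]. The quantity $K_N(x,x)$ is the maximum of $p(x)^2/\nu_1(p^2)$ over polynomials of degree less than $N$. It can only increase when $\rho$ is replaced by the Jacobi weight that bounds it from below in Lemma 8. Therefore
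$$K_N(x,x)\le CN\,(b-x+N^{-2})^{-\alpha}\,(x-a+N^{-2})^{-e-1/2},\qquad a\le x\le b.\tag{25}$$

**Lemma 9.** *If $N\to\infty$ and $N^2(b-b(t))/\gamma\to r^2>0$, then $H_N(t)/H_N(1)\to\tau(r)^\epsilon$.*

**Proof.** Computing the Gram determinants in the basis $(p_j)$ gives
$$\frac{H_N(t)}{H_N(1)}=\det\big(\mathbf 1_{j=k}-\nu_1(\sigma_tp_jp_k)\big)_{j,k<N}=\sum_{k\ge0}\frac{(-1)^k}{k!}\int\det\big(K_N(x_i,x_j)\big)_{i,j\le k}\prod_{i=1}^k\sigma_t(x_i)\,\nu_1(dx_i).\tag{26}$$
By Hadamard's inequality, the integrand of order $k$ is dominated by the $k$th tensor power of the measure
$$m_N(dx)=K_N(x,x)\,\sigma_t(x)\,\nu_1(dx)=K_N(x,x)\int_t^1\omega_s(dx)\,ds.$$
Note that $1-t=O(N^{-2\alpha})$, by (22).

Consider first the right half of $[a,b]$. Write $x=b-\gamma\lambda/N^2$ and $b(s)=b-\gamma\lambda_s/N^2$. The numbers $\lambda_s$ are bounded for $s\in[t,1]$, and $\omega_s$ has density at most $C(b(s)-x)^{-1/2}$ on this half. For $A\ge0$, (25) shows that the part $\{\lambda>A\}$ of this half has $m_N$-mass at most
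$$C(1-t)N^{2\alpha}\sup_s\int_{\max(A,\lambda_s)}^\infty\frac{d\lambda}{(1+\lambda)^\alpha\sqrt{\lambda-\lambda_s}}\le C(1+A)^{1/2-\alpha}.$$
In the bipartite case, the left half behaves in the same way by symmetry. Otherwise, its mass is at most
$$C(1-t)N\int_0^\infty\frac{du}{(u+N^{-2})\sqrt u}=O(N^{2-2\alpha}),$$
which tends to $0$.

Thus $m_N$ has bounded mass, and is tight in the variable $\lambda$ near $b$, and also near $a$ in the bipartite case. By (23) and (25), its density in $\lambda$ is bounded on bounded intervals. Finally, $\sigma_t(x)\to\mathbb P(X\lambda\le r^2)$ by (23).

If $q$ is not bipartite, (24) and dominated convergence show that (26) tends to
$$\sum_{k\ge0}\frac{(-1)^k}{k!}\int\det\big(\mathbb J(\lambda_i,\lambda_j)\big)_{i,j\le k}\prod_{i=1}^k\mathbb P(X\lambda_i\le r^2)\,d\lambda_i=\tau(r).$$

If $q$ is bipartite, then $K_N(-x,-x')=K_N(x,x')$, and it remains to see that the two edges decouple. Let $x$ and $x'$ be as in (24). The Christoffel–Darboux formula gives
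$$|K_N(x,-x')|\le C\big(|p_N(x)p_{N-1}(x')|+|p_{N-1}(x)p_N(x')|\big).$$
Now $p_N(x)^2=K_{N+1}(x,x)-K_N(x,x)$, and this is $o(K_N(x,x))$ because (24) is locally uniform. The same holds for $p_{N-1}(x)^2$. The limit kernel is therefore block diagonal, with two copies of $\mathbb J$, and (26) tends to $\tau(r)^2$. ∎

### 4.3. Proof of Theorem 7

Combining (3) and (4) gives the exact identity
$$-\log\frac{H_N(t)}{H_N(1)}=-\frac{N(N+1)}2\log t+\mathbb M\Big((1-t^{|\mathfrak m|-2})\,\frac{(N-d)(N-d+1)}2;\;d<N\Big).\tag{27}$$
Take $t=e^{-\mu/n}$ and $N=\lfloor rL_n\rfloor$, with the notation of Section 3.2.

The first term on the right of (27) tends to $0$, since $\alpha>1$. As $cL_n^2n^{-1/\alpha}=\epsilon/2$, the second term is
$$\frac\epsilon4\,\eta_n\big((1-e^{-\mu v})(r-y)_+^2\big)+o(1).$$
By (22), $N^2(b-b(t))/\gamma\to r^2\mu^{1/\alpha}$. So Lemma 9 gives
$$\eta_n\big((1-e^{-\mu v})(r-y)_+^2\big)\to-4\log\tau(r\mu^{1/2\alpha}).\tag{28}$$

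The right-hand side does not depend on $q$. For $q=q^*$, the left-hand side tends to the corresponding integral against the measure $\eta$ of Section 3.2. Taking $\mu=1$ proves (21).

For general $q$, let $(1-e^{-v})\tilde\eta$ be a limit point of $(1-e^{-v})\eta_n$. By (28), $\tilde\eta$ and $\eta$ give the same integral to $(1-e^{-\mu v})(r-y)_+^2$, for all $\mu,r>0$. Differentiating three times in $r$, in the sense of distributions, and using the uniqueness of Laplace transforms, we find that they agree on $\{y<\infty\}$. They have the same first marginal, so $\tilde\eta=\eta$. As in Section 3.2, it follows that $\Delta_n$ converges in distribution to $(\epsilon/2c)^{1/2}\Delta$.

It remains to exclude an atom at $0$. We have $\mathbb P(X\le u)\le Cu^\alpha$ and $\mathbb J(\lambda,\lambda)\le C\min(\lambda^{\alpha-1/2},\lambda^{-1/2})$. Hence
$$1-\tau(r)\le\int_0^\infty\mathbb J(\lambda,\lambda)\,\mathbb P(X\lambda\le r^2)\,d\lambda\le Cr^{2\alpha}.$$
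By (21), $r^2\,\mathbb P(\Delta=0)\le-4\log\tau(r)=O(r^{2\alpha})$ as $r\to0$. Since $\alpha>1$, this gives $\mathbb P(\Delta=0)=0$. ∎
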